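\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\sh}{\mathsf h}
\newcommand{\sm}{\mathsf m}
\newcommand{\sr}{\mathsf r}
\newcommand{\sk}{\mathsf k}
\newcommand{\sy}{\mathsf y}
\newcommand{\sw}{\mathsf w}
\newcommand{\sv}{\mathsf v}
\newcommand{\sz}{\mathsf z}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}

\begin{document}

\title{The stability threshold for the 3D Couette flow\\ at and below the critical Sobolev regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
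\maketitle

\begin{abstract}
We consider perturbations of the plane Couette flow in the 3D incompressible Navier-Stokes equations on $\T\times\R\times\T$ with small viscosity $\nu$. We prove that, for small $\delta$, a perturbation of size $\delta\nu$ in the scaling-critical space $H^{1/2}$ gives a global solution, which is within $O(\delta)$ of the Couette flow in $W^{1,\infty}$ for $t\ge1$ and converges back to it. The size $\nu$ was previously known for data in $H^2$. The $x$-dependent part of the solution decays like $\exp(-ct\min(1,\nu t)^{1/2})$. We then show that for every $\sigma\ge0$ the threshold in $H^\sigma$ for remaining close to the Couette flow in this sense is exactly of order $\nu^{\max(1,\,5/4-\sigma/2)}$, solutions being understood in the sense of Leray when $\sigma<1/2$. A stability theorem on $\R^3$ follows by scaling.
\end{abstract}

\setcounter{tocdepth}{1}
{\small\tableofcontents}

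\section{Introduction}

\subsection{The problem}

Let $(x,y,z)\in\T\times\R\times\T$ with $\T=\R/2\pi\mathbb Z$, and let $\nu\in(0,1]$ be the inverse Reynolds number. The velocity field $(y,0,0)+u$ solves the incompressible Navier-Stokes equations if and only if
\begin{equation}\label{NSC}
\partial_tu+y\partial_xu-\nu\Delta u+u^2e_1+\nabla p=-u\cdot\nabla u,\qquad \nabla\cdot u=0,\qquad u(0)=u_{in}.
\end{equation}
Bedrossian, Germain and Masmoudi \cite{BGM} asked for the least exponent $\gamma$, as a function of $\sigma$, such that perturbations of size $\nu^\gamma$ in $H^\sigma$ stay small in a suitable sense and tend to zero. This paper answers the question for all $\sigma\ge0$ when smallness is measured in $W^{1,\infty}$ after an initial layer. That norm compares the perturbation of the velocity gradient with the background shear.

\subsection{Background and earlier work}

The idea that the basin of stability of a laminar flow shrinks with $\nu$ goes back to Kelvin \cite{Kel}, and its formulation as a power law to Trefethen, Trefethen, Reddy and Driscoll \cite{TTRD}. For \eqref{NSC}, stability for Gevrey data of size $\nu$ was proved in \cite{BGM1}, and larger Gevrey data were studied in \cite{BGM2}. The main theorem of \cite{BGM} gives stability when $\norm{u_{in}}_{H^\sigma}\le\delta\nu^{3/2}$ with $\sigma>9/2$.

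Wei and Zhang \cite{WZ} replaced this condition by $\norm{u_{in}}_{H^2}\le\delta\nu$, and showed that the $x$-dependent modes then decay like $e^{-c\nu^{1/3}t}$. To our knowledge this is the best result so far. The size $\nu$ in $H^2$ has also been reached in a no-slip channel by Chen, Wei and Zhang \cite{CWZ}, and on $\T\times\R^2$, under a further low-frequency condition, by Chen, Yang and Yu \cite{CYY}. Rough data can be reduced to $H^2$ data by smoothing over a unit time, but this requires the size $\nu^{7/4}$ in $H^{1/2}$ and $\nu^2$ in $L^2$. In two dimensions, low regularity is known to change the threshold \cite{MZ,LMZ}.

\subsection{Streak solutions and linear effects}\label{sec:streak}

For $x$-independent solutions, called \emph{streaks}, $(u^2,u^3)$ solves the 2D Navier-Stokes equations and $u^1$ solves an advection-diffusion equation with source $-u^2$. Smooth streaks are therefore global. If $U$ is a streak with viscosity $1$, then
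\begin{equation}\label{streakscale}
u(t)=(U^1,\nu U^2,\nu U^3)(\nu t)
\end{equation}
is a streak with viscosity $\nu$. The growth of $u^1$ by a factor $\nu^{-1}$ visible here is the \emph{lift-up effect} \cite{EP}.

In the linearized equation, a wave with frequency $(k,\eta,l)$ has frequency $(k,\eta-kt,l)$ at time $t$. It can be amplified as it approaches the critical time $\eta/k$, after which its second component decays \cite{Orr}. Viscosity removes it on the time scale $(\nu k^2)^{-1/3}$ \cite{Kel}. The amplification is paid for with regularity, and $H^{1/2}$ is not enough to keep it bounded as $\nu\to0$.

\subsection{Statement of results}

We write $f_0$ for the average of $f$ in $x$ and $f_{\neq}=f-f_0$. Initial data are always real and divergence free.

\begin{theo}\label{thm1}
There are absolute constants $\delta_0,c>0$ with the following property. If $\nu\in(0,1]$ and
\[
\epsilon=\norm{u_{in}}_{H^{1/2}}\le\delta_0\nu,
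\]
then \eqref{NSC} has a unique solution $u\in C([0,\infty);H^{1/2})\cap L^2_{loc}([0,\infty);H^{3/2})$. With absolute implicit constants, it satisfies for all $t>0$
\begin{subequations}
\begin{align}
\norm{u(t)}_{H^{5/2}}+\norm{u(t)}_{W^{1,\infty}}&\lesssim(1+t^{-1})\,\epsilon/\nu,\label{close}\\
\norm{u(t)}_{H^{1/2}}\lesssim\min(1+t,\nu^{-1})\,\epsilon,\qquad\norm{u_0^{2,3}(t)}_{H^{1/2}}&\lesssim\epsilon,\label{lift}\\
\norm{u_{\neq}(t)}_{L^2}&\lesssim\epsilon\,(1+t)^{1/2}e^{-ct\min(1,\nu t)^{1/2}},\label{ED}\\
\norm{(1+t)^{-1/2}u^2_{\neq}}_{L^2(0,\infty;L^2)}&\lesssim\epsilon.\label{ID}
\end{align}
\end{subequations}
The left side of \eqref{close} tends to $0$ as $t\to\infty$.
\end{theo}

The space $H^{1/2}$ is critical for the Navier-Stokes scaling \cite{FK}, and below it we work with weak solutions. A \emph{Leray solution} of \eqref{NSC} is a distributional solution in $L^2_{loc}([0,\infty);H^1)$, weakly continuous in $L^2$, such that
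\begin{equation}\label{EI}
\frac12\norm{u(t)}_{L^2}^2+\nu\int_s^t\norm{\nabla u}_{L^2}^2\le\frac12\norm{u(s)}_{L^2}^2-\int_s^t\!\!\int u^1u^2
\end{equation}
for $s=0$ and almost every $s>0$, and all $t\ge s$. Leray's construction applies to any $u_{in}\in L^2$, since $y\partial_x$ is skew-adjoint and commutes with cutoffs in $y$.

\begin{theo}\label{thm2}
Let $\sigma\ge0$ and
\[
\gamma(\sigma)=\max\Big(1,\ \frac54-\frac\sigma2\Big).
\]
\begin{itemize}
\item[(i)] There is an absolute $\delta_1>0$ such that, if $\nu\in(0,1]$, $\delta\le\delta_1$ and $\norm{u_{in}}_{H^\sigma}\le\delta\nu^{\gamma(\sigma)}$, then every Leray solution satisfies $\norm{u(t)}_{H^{5/2}}+\norm{u(t)}_{W^{1,\infty}}\lesssim\delta$ for $t\ge1$, and these norms tend to $0$ as $t\to\infty$.
\item[(ii)] For every $M\ge1$ there is $K=K(M,\sigma)$ such that, for all small $\nu$, there are smooth data with $\norm{u_{in}}_{H^\sigma}\le K\nu^{\gamma(\sigma)}$ and $\norm{u_{in}}_{W^{1,\infty}}\le1/M$ for which every Leray solution has $\norm{\partial_zu^1(t)}_{L^\infty}\ge M$ at some time $t\ge M$.
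\end{itemize}
\end{theo}

Since the hypothesis of Theorem \ref{thm1} is scale invariant, we can also send the periods to infinity.

\begin{cor}\label{cor}
Let $\nu>0$, $u_{in}\in H^{1/2}(\R^3)$ and $\epsilon=\norm{u_{in}}_{\dot H^{1/2}}<\delta_0\nu$. Then \eqref{NSC} on $\R^3$ has a unique global solution in $L^\infty_{loc}L^2\cap L^2_{loc}H^1\cap L^4_{loc}L^6$, and for $t\ge1$
\[
\norm{u(t)}_{L^\infty}\lesssim\epsilon\nu^{-1/2},\qquad\norm{\nabla u(t)}_{L^\infty}\lesssim\epsilon\nu^{-1}t^{-1/2}.
\]
\end{cor}

\begin{rema}
The exponential in \eqref{ED} is $e^{-c(\nu^{1/3}t)^{3/2}}$ until $t=\nu^{-1}$ and $e^{-ct}$ afterwards. It thus decays faster than the one in \cite{WZ}. On the other hand, \cite{BGM,WZ} use their stronger hypotheses to bound higher norms by $\epsilon$, and we do not reprove those bounds.
\end{rema}

\begin{rema}
Part (ii) of Theorem \ref{thm2} shows that the solution leaves any prescribed Lipschitz neighborhood of the Couette flow. It does not show a transition to sustained turbulence, and we make no claim on the threshold for that. For $\sigma\ge1/2$, (ii) is the familiar lift-up obstruction. For $\sigma<1/2$ it comes from lift-up localized at the length scale $\nu^{1/2}$. At $\sigma=0$ the threshold energy is $\nu^{5/2}$. For comparison, computations of minimal seeds of turbulence between walls suggest $\nu^{2.7}$ \cite{DMBH}.
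\end{rema}

\subsection{Discussion of the proof}

The main obstacle is the term $u_0^1\partial_xu_{\neq}$. It acts at a rate which can reach $\delta_0|k|$, far above the enhanced dissipation rate $\nu^{1/3}|k|^{2/3}$. In \cite{BGM,WZ} it is removed by coordinates and unknowns adapted to the streak, at a cost of several derivatives.

We use instead that at time $t\le\nu^{-1}$ the solution is analytic in $y$ with radius of order $\sqrt{\nu t}$, however rough the data. This is expressed through a weight like $\exp(c\sqrt{\nu t}\,|\eta+kt/4|)$. Because of the shift $kt/4$, the shear moves all frequencies with $|\eta|<|k|t/4$ towards smaller weight, which gives a damping rate $c\sqrt{\nu t}\,|k|$. The remaining frequencies are damped by viscosity. With this rate the whole nonlinearity, including the streak, is a perturbation, and the solution is found by contraction. To reach $H^{1/2}$ we combine the weight with algebraic multipliers which track the size of each component under the linear flow.

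Exponential weights measuring parabolic smoothing originate with Foias and Temam \cite{FT}; see \cite{LR} for critical spaces, and \cite{BMV} for their use on rough data near the 2D Couette flow. The gain from the shift is a Fourier form of the complex deformations of resonance theory, applied to viscosity limits in \cite{GZ}. Our use of the integrability in time of $|k|\sqrt{k^2+l^2}/(k^2+(\eta-kt)^2+l^2)$ follows \cite{BGM,WZ}.

\section{Preliminaries and outline of the proof}

\subsection{Notations}

Frequencies are $\xi=(\xi_1,\xi_2,\xi_3)=(k,\eta,l)\in\mathbb Z\times\R\times\mathbb Z$, and $\int d\xi=\sum_{k,l}\int d\eta$. We set $h=(k^2+l^2)^{1/2}$ and $\jap\xi=1+|\xi|$, and read $|k|/h$ as $0$ if $h=0$. Except in \S\ref{sec:opt}, the constants in $\lesssim$ and $\approx$ are absolute. The scales attached to the time $t$ are
\[
\tau=\min(t,\nu^{-1}),\qquad\theta=1+\tau,\qquad\lambda=\sqrt{\nu\tau}\le1,\qquad N=\lambda^{-1},\qquad n=\min(\theta,N).
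\]
Note that $\tau N^2=\nu^{-1}$ and $1+N/\theta\approx N/n$.

\subsection{Change of unknowns}

Consider the linear problem
\begin{equation}\label{lin}
\partial_tu+y\partial_xu-\nu\Delta u+u^2e_1+\nabla p=f,\qquad\nabla\cdot u=0,\qquad u(0)=u_{in}.
\end{equation}
Let $D=\partial_t-k\partial_\eta$ be the derivative along the \emph{characteristics} $\xi(t)=(k,\eta(0)-kt,l)$, and let $\mathbb P$ be the projection on $\xi^\perp$. Then \eqref{lin} reads
\[
D\hat u+\nu|\xi|^2\hat u+\hat u^2\big(e_1-2k\xi/|\xi|^2\big)=\mathbb P\hat f.
\]
We use the Craya-Herring orthonormal basis of $\xi^\perp$,
\[
e_\alpha=\frac{(-\eta k,\,h^2,\,-\eta l)}{h|\xi|},\qquad e_\beta=\frac{(l,0,-k)}{h}\qquad(e_\alpha=e_3,\ e_\beta=e_1\text{ if }h=0),
\]
and put $\alpha=e_\alpha\cdot\hat u$, $\beta=e_\beta\cdot\hat u$. Since $\hat u^2=h\alpha/|\xi|$ and $D|\xi|^2=-2k\eta$,
\begin{equation}\label{ab}
(D+\nu|\xi|^2)(|\xi|\alpha)=|\xi|\,e_\alpha\cdot\hat f,\qquad(D+\nu|\xi|^2)\beta=-\frac{l}{|\xi|}\alpha+e_\beta\cdot\hat f.
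\end{equation}
These are the classical equations for $\Delta u^2$ and for the second component of the vorticity.

\subsection{The Fourier multipliers}

Define
\begin{gather*}
\rho=\jap\xi+\tau|k|,\qquad\Phi=\frac\lambda{14}\Big(\Big|\eta+\frac{k\tau}4\Big|+\frac{|k|t}6\Big),\\
a=1+\lambda h,\qquad b=1+\lambda\jap\xi,\qquad d=a+\lambda\tau|k|,\qquad\Lambda=1+\lambda\rho.
\end{gather*}
Both $\rho$ and $\Phi$ are subadditive in $\xi$. Also $\rho\ge\theta|k|$, $a\le b\le\Lambda$ and $a\le d\le\Lambda$. The weights of $\alpha$ and $\beta$ are
\[
m=\frac{a\jap\xi}{b},\qquad
\mu=\begin{cases}|k|+m/\theta,&k\ne0,\\ m^2/(\theta\jap l+m),&k=0.\end{cases}
\]
For any vector field $f$ we set
\[
[f](t,\xi)=W\big(m|e_\alpha\cdot\hat f|+\mu|e_\beta\cdot\hat f|\big),\qquad W=e^\Phi\Lambda^{10}\rho^{-1/2}.
\]
At $t=0$ we have $[u]\approx\jap\xi^{1/2}|\hat u_{in}|$. We shall see that $[u]$ decays along characteristics at a rate comparable to
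\[
\Gamma=\nu|\xi|^2+\lambda|k|+\frac{|k|h}{|\xi|^2}+\frac{\lambda\jap\xi}{t}\mathbf 1_{t\le1/\nu}.
\]

\subsection{The fixed point}

Let $\X$ be the Banach space of real divergence free fields on $t\in(0,\infty)$ for which the first of the following quantities is finite:
\[
\norm u_\X=\norm{[u]}_{L^\infty_tL^2_\xi}+\norm{\Gamma^{1/2}[u]}_{L^2_tL^2_\xi},\qquad\norm f_\Y=\norm{\Gamma^{-1/2}[f]}_{L^2_tL^2_\xi}.
\]

\begin{prop}\label{prop:lin}
The solution of \eqref{lin} satisfies $\norm u_\X\lesssim\norm{u_{in}}_{H^{1/2}}+\norm f_\Y$. If the right side is finite, then $u\in C([0,\infty);H^{1/2})$ and $\norm{[u](t)}_{L^2}\to0$ as $t\to\infty$.
\end{prop}

\begin{prop}\label{prop:bil}
For $u,v\in\X$ we have $\norm{u\cdot\nabla v}_\Y\lesssim\nu^{-1}\norm u_\X\norm v_\X$.
\end{prop}

These are proved in \S\ref{sec:lin} and \S\ref{sec:bil}. If $\epsilon\le\delta_0\nu$ with $\delta_0$ small, they show that the map sending $v$ to the solution of \eqref{lin} with $f=-v\cdot\nabla v$ is a contraction of a ball of radius $C\epsilon$ in $\X$. Hence \eqref{NSC} has a solution with
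\begin{equation}\label{fixed}
\norm u_\X\lesssim\epsilon,\qquad u\in C([0,\infty);H^{1/2}),\qquad\lim_{t\to\infty}\norm{[u](t)}_{L^2}=0.
\end{equation}

\subsection{Estimates following from the definitions}

For $t>0$, the behavior of the multipliers at low frequencies is described by
\[
\sh=\frac{\lambda h}a,\qquad\sm=\frac{\lambda\jap\xi}b,\qquad\sr=\frac{\lambda\rho}\Lambda,\qquad\sk=\min(1,\lambda\theta|k|).
\]
Since $s\mapsto s/(1+s)$ is increasing and subadditive, $\sh,\sm,\sr$ are subadditive in $\xi$, and
\begin{equation}\label{basic}
\sh\le\sm\le\sr\le1,\qquad\tfrac12\sk\le\sr\le\sm+\sk,\qquad\lambda\theta|k|\le d\,\sk,\qquad m=N\sm a\ge\max(h,\tfrac12).
\end{equation}
We also have
\begin{equation}\label{mu}
N\sr d\approx\theta|k|+m\lesssim\theta\mu,\qquad\mu\lesssim m.
\end{equation}
The bounds on $\mu$ follow from $m\gtrsim1+h$. The equivalence amounts to $\sr d\approx\lambda\tau|k|+\sm a$. If $\Lambda\le2$, both sides are comparable to $\lambda\rho$. If $\Lambda\ge2$, then $\sr\approx1$, and either $\lambda\jap\xi\ge\frac12$, so that $\sm\approx1$, or $a\le\frac32$ and $\lambda\tau|k|\ge\frac12$. In each case the equivalence follows.

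Put $\sz=\sk^{1/2}/\sh$ for $k\ne0$ and $\sz=0$ for $k=0$, and
\[
\sy=\begin{cases}\sr^{-1/2},&k\ne0,\\ \sr^{-1/2}\big(\jap l/m+1/\theta\big),&k=0,\end{cases}
\qquad\sw=\frac{\sr^{1/2}\sh}{\sm^2},\qquad\sv=\sr^{-1/2}+\sz.
\]

\begin{lemma}\label{lem:comp}
Let $(\theta_1,\theta_2,\theta_3)=(\theta,1,1)$ and $(p_1,p_2,p_3)=(\sy/d,\ \sw/b,\ \sv/a)$. If $\nabla\cdot u=0$, then
\begin{align}
|\hat u^j|&\lesssim\theta_j\lambda^{1/2}e^{-\Phi}\Lambda^{-19/2}\,p_j\,[u],\qquad j=1,2,3,\label{comp}\\
|\hat u|&\lesssim\theta e^{-\Phi}\Lambda^{-9}\rho^{-1/2}[u].\label{crude}
\end{align}
\end{lemma}

\begin{proof}
From $\hat u=\alpha e_\alpha+\beta e_\beta$ and $\mu\lesssim m$ we get
\[
|\hat u|\lesssim\frac{[u]}{W\mu},\qquad|\hat u^2|\le\frac{h}{|\xi|m}\frac{[u]}W,\qquad|\hat u^3|\le\Big(\frac1m+\frac{|k|}{h\mu}\Big)\frac{[u]}W,
\]
where $W^{-1}=\lambda^{1/2}e^{-\Phi}\Lambda^{-19/2}N\sr^{1/2}$. By \eqref{mu}, the first bound gives \eqref{crude}, and \eqref{comp} for $j=1$, $k\neq0$. For $j=1$, $k=0$, use the definition of $\mu$, with $\sr=\sm$ and $d=a$. For $j=2$ we may assume $h\ne0$, and then $h/m=\sh/\sm$ and $|\xi|\approx N\sm b$.

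For $j=3$, we have $N\sr^{1/2}/m=\sr^{1/2}/(\sm a)$. This is $\lesssim\sr^{-1/2}/a$ if $\sk\le\sm$, and $\lesssim\sz/a$ otherwise. Finally, for $k\ne0$,
\[
\frac{N\sr^{1/2}|k|}{h\mu}\lesssim\frac{\theta|k|}{hd\,\sr^{1/2}}\le\frac{\sk}{a\sh\,\sr^{1/2}}\lesssim\frac\sz a.\qedhere
\]
\end{proof}

\subsection{Relative energy and the proof of Theorem \ref{thm1}}

Let $u$ be a Leray solution, and let $v\in C([0,T];H^{1/2})\cap L^2(0,T;H^{3/2})$ solve \eqref{NSC} with an additional force $F\in L^1L^2$. Then $w=u-v$ satisfies the usual relative energy inequality
\begin{equation}\label{rel}
\frac12\norm{w(t)}_{L^2}^2+\nu\int_0^t\norm{\nabla w}_{L^2}^2\le\frac12\norm{w(0)}_{L^2}^2-\int_0^t\!\!\int\big(w^1w^2+(w\cdot\nabla v+F)\cdot w\big).
\end{equation}
It is obtained as without the shear \cite{LR}, from \eqref{EI}, the energy equality for $v$, and the evolution of $\int u\cdot v$. The last two are computed on the Fourier side along characteristics, where the coefficient $y$ does not appear. The cubic terms converge because $v\in L^4H^1$. Since
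\[
\Big|\int(w\cdot\nabla v)\cdot w\Big|\le\norm w_{L^3}\norm{\nabla w}_{L^2}\norm v_{L^6},
\]
Gr\"onwall's lemma gives weak-strong uniqueness.

\begin{proof}[Proof of Theorem \ref{thm1}]
Take $u$ from \eqref{fixed}. By \eqref{crude} and $\Gamma\ge\nu|\xi|^2$,
\begin{equation}\label{Hhalf}
\norm{u(t)}_{H^{1/2}}\lesssim\theta\epsilon,\qquad\norm{u(t)}_{H^{5/2}}\lesssim\theta N^2\epsilon,\qquad\nu^{1/2}\norm{\theta^{-1}\nabla u}_{L^2H^{1/2}}\lesssim\epsilon.
\end{equation}
So $u$ lies in the stated class, where it is unique by \eqref{rel}. By \eqref{crude}, Cauchy-Schwarz and \eqref{vol},
\begin{equation}\label{Linf}
\norm{\nabla^ju(t)}_{L^\infty}\lesssim\theta N^{j+1}n^{-1/2}\epsilon,\qquad j=0,1.
\end{equation}
As $\theta N^2\lesssim(1+t^{-1})/\nu$, this proves \eqref{close}. In the fixed-time bounds, $\epsilon$ can be replaced by $\norm{[u](t)}_{L^2}$, which gives the convergence to $0$.

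Next, $m\ge\jap\xi/\Lambda$ implies $|\alpha|\le\rho^{1/2}\jap\xi^{-1}[u]$. For $k=0$ we have $|\hat u^{2,3}|\le|\alpha|$ and $\rho=\jap\xi$, which completes \eqref{lift}. For $k\ne0$ we have $\rho\lesssim\theta|\xi|$, so
\[
|\hat u^2|^2\lesssim\theta h^2|\xi|^{-3}[u]^2\le\theta\Gamma[u]^2,
\]
which gives \eqref{ID}. Finally, \eqref{ED} follows from \eqref{crude}, because $\rho\ge\theta$ and $\Phi\ge\lambda t/84$ for $k\ne0$.
\end{proof}

\section{The linear estimate}\label{sec:lin}

In this section we prove Proposition \ref{prop:lin}. Fix a characteristic, regard all symbols as functions of time along it, and let $I(s,t)=\int_s^t\Gamma$.

\subsection{The exponential weight}

\begin{lemma}\label{lem:exp}
For $0\le s\le t$, we have $\Phi(t)-\Phi(s)-\nu\int_s^t|\xi|^2\le C-I(s,t)/56$.
\end{lemma}

\begin{proof}
We have $0\le\dot\tau\le1$, $0\le\dot\lambda\le\lambda/(2\tau)$ and $\frac d{dt}(\lambda t)\le\frac32\lambda$. If $|\eta|<|k|\tau/4$, then $\eta+k\tau/4$ has the sign of $k$ and modulus at most $|k|\tau/2$, so
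\[
14D\Phi\le\lambda|k|\big(\tfrac14-\tfrac34+\tfrac14\big)=-\tfrac14\lambda|k|.
\]
If $|\eta|\ge|k|\tau/4$, then
\[
14D\Phi\le\lambda|\eta|/\tau+\tfrac54\lambda|k|\le-\tfrac14\lambda|k|+7\lambda|\eta|/\tau.
\]
Set
\[
\Gamma_*=\frac{|k|h}{|\xi|^2}+\frac\lambda t\big(1+|\xi|\mathbf 1_{\lambda|\xi|\le1}\big)\mathbf 1_{t\le1/\nu}.
\]
For $t\le1/\nu$ we have $\lambda\jap\xi/t\le\nu|\xi|^2+\Gamma_*$. For $t>1/\nu$, either $k=0$ and $D\Phi=0$, or $k\neq0$ and $\lambda|\eta|/\tau\le\nu|\xi|^2$. Hence $\Gamma\le2\nu|\xi|^2+\lambda|k|+\Gamma_*$ and
\[
D\Phi-\nu|\xi|^2\le-\tfrac12\nu|\xi|^2-\tfrac1{56}\lambda|k|+\tfrac12\Gamma_*\le-\tfrac1{56}\Gamma+\Gamma_*.
\]

It remains to show that $\int_0^\infty\Gamma_*\lesssim1$. We have $\int|k|h|\xi|^{-2}dt\le\pi$ and $\int_0^{1/\nu}\lambda\,dt/t=2$. For the last term, let $t_c=|\eta(0)/k|$, or $t_c=0$ if $k=0$. The interval $[t_c/2,2t_c]$ contributes at most $\log4$. Outside it, $|\xi(t)|$ is comparable to the nondecreasing function $R(t)=|\xi(0)|+|k|t$. The contribution is then $\lesssim\int_0^{t_1}\lambda R\,dt/t\le2(\lambda R)(t_1)\lesssim1$, where $t_1\le1/\nu$ is the last time at which $\lambda R\le C$.
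\end{proof}

\subsection{The algebraic weights}

\begin{lemma}\label{lem:prop}
Solutions of \eqref{ab} with $f=0$ satisfy $[u](t)\lesssim e^{-I(s,t)/60}[u](s)$ for $0\le s\le t$.
\end{lemma}

\begin{proof}
Let $J=1+I(s,t)$. By Lemma \ref{lem:exp} we may drop $e^\Phi$ and the viscous factor, and it suffices to bound the growth of $\Lambda^{10}\rho^{-1/2}(m|\alpha|+\mu|\beta|)$ by a power of $J$ when $D(|\xi|\alpha)=0$ and $D\beta=-l\alpha/|\xi|$. Let $s\le r\le t$. If $h\ne0$, then $\Gamma\ge\nu$, so
\begin{equation}\label{ts}
(t-s)/\theta(t)\le1+\nu(t-s)\le J.
\end{equation}
In particular $\rho(s)\le\rho(t)+|k|(t-s)\le2J\rho(t)$.

Direct differentiation gives $|Da|+|Db|+|D\Lambda|\lesssim\Gamma$. As $a,b,\Lambda\ge1$, each of them changes on $[s,t]$ by a factor $\lesssim J$. Moreover $\jap\xi/|\xi|$ is either constant or between $1$ and $2$. Therefore
\begin{equation}\label{malpha}
(m|\alpha|)(r)\lesssim J^2(m|\alpha|)(s).
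\end{equation}

As a function of $\lambda$ and $\jap\xi$, $m$ is nonincreasing in $\lambda$ and $1$-Lipschitz in $\jap\xi$. Hence $m(t)\le m(r)+|k|(t-r)$. We claim that
\begin{equation}\label{muclaim}
\mu(t)\le2J\mu(s),\qquad\mu(t)\,\frac{|l|}{|\xi(r)|\,m(r)}\le2J\Gamma(r)+\frac2{\theta(t)}.
\end{equation}
If $k\ne0$, then \eqref{ts} gives $\mu(t)\le2J|k|+m(r)/\theta(t)$, and the claim follows from
\[
\frac{|k|h}{|\xi|m}=\frac{|k|h}{|\xi|a}\Big(\frac1{\jap\xi}+\lambda\Big)\le\Gamma.
\]
If $k=0$, then $m$ and $\mu$ are nonincreasing, and for $l\ne0$ we have $\mu(t)|l|\le m(t)^2/\theta(t)\le2|\xi|m(r)/\theta(t)$. This proves \eqref{muclaim}. Integrating the equation for $\beta$ and using \eqref{ts}--\eqref{muclaim}, we conclude that
\[
(\mu|\beta|)(t)\lesssim J(\mu|\beta|)(s)+J^4(m|\alpha|)(s).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lin}]
By Duhamel's formula and Lemma \ref{lem:prop},
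\[
[u](t)\lesssim e^{-I(0,t)/60}[u](0)+\int_0^te^{-I(s,t)/60}[f](s)\,ds.
\]
In the variable $T=I(0,t)\in[0,\infty)$, the integral is the convolution of $e^{-T/60}\mathbf 1_{T>0}$ with $[f]/\Gamma$. Young's inequality gives
\[
\sup_t\,[u]^2+\int_0^\infty\Gamma[u]^2\,dt\lesssim[u](0)^2+\int_0^\infty\Gamma^{-1}[f]^2\,dt,
\]
and $[u](t)\to0$ when the right side is finite. The map $\xi(0)\mapsto\xi(t)$ preserves measure, so integrating over the characteristics proves the estimate. The convergence to $0$ and, by \eqref{crude}, the continuity in $H^{1/2}$ follow by dominated convergence.
\end{proof}

\section{The bilinear estimate}\label{sec:bil}

In this section we prove Proposition \ref{prop:bil}. Let $f=u\cdot\nabla v$. It suffices to show that, at each fixed $t>0$,
\begin{equation}\label{goal}
\norm{\Gamma^{-1/2}[f]}_{L^2}\lesssim\tau N^2\Big(\norm{[u]}_{L^2}\norm{\Gamma^{1/2}[v]}_{L^2}+\norm{\Gamma^{1/2}[u]}_{L^2}\norm{[v]}_{L^2}\Big).
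\end{equation}

\subsection{Bounds on the symbols}

Let $G=\Lambda+b^2$. Unless $h=0$ and $t>1/\nu$, we have $\tau\Gamma\gtrsim\lambda\rho+\lambda^2|\xi|^2\gtrsim\sr G$. In the exceptional case, $\tau\Gamma=|\xi|^2$ and $G\approx\jap\xi^2$. So in all cases
\begin{equation}\label{G}
\tau\Gamma\gtrsim\sr G\,|\xi|^2/\jap\xi^2,\qquad G\lesssim1+\tau\Gamma.
\end{equation}
The singularities in $\eta$ and in $l$ will be controlled by
\[
Y=\frac{(Nh)^{1/2}}{|\xi|},\qquad Z=\begin{cases}N\sk^{1/2}/h,&k\ne0,\\ N/(\jap l+N/\theta),&k=0.\end{cases}
\]
Note that $Z$ does not depend on $\eta$. Since $\sum_lh^{-2}\lesssim1/|k|$ and $N\sk\le n|k|$ for $k\ne0$,
\begin{equation}\label{YZ}
\sup_{k,l}\int Y^2\,d\eta\le\pi N,\qquad\sup_k\sum_lZ^2\lesssim Nn.
\end{equation}
From \eqref{basic} and $1/\sh=1+N/h$ we read off $\sz\le1+Z$ and
\begin{equation}\label{five}
\sr\,\sy+\sm\,\sw+\sh\,\sv\lesssim\sr^{1/2},\qquad\sr\,\sv\lesssim\sr^{1/2}(1+Z),\qquad\sv\lesssim\sr^{-1/2}+Z.
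\end{equation}
The growth of $u^2$ near the critical time is controlled by
\begin{equation}\label{Orr}
G^{1/2}\sw\lesssim(1+Y)(1+\tau\Gamma)^{1/2}.
\end{equation}
Indeed, if $\lambda\jap\xi\ge1$, then $\sw\lesssim1$ and \eqref{G} applies. Otherwise $G\approx\Lambda$, and
\[
G\sw^2\lesssim Y^2\frac{\rho h}{\jap\xi^2}\le Y^2\Big(1+\frac{\tau|k|h}{|\xi|^2}\Big).
\]

\subsection{The structure of the nonlinearity}

The formulas for $e_\alpha,e_\beta$ and the bound $\mu\lesssim m$ give
\[
[f]\lesssim Wm\sum_i\omega_i|\hat f^i|,\qquad\omega_1=\frac{|k|}h+\frac\mu m,\quad\omega_2=\frac h{|\xi|},\quad\omega_3=1.
\]
We claim that
\begin{equation}\label{omega}
\theta\omega_1\lesssim\frac da(1+Z),\qquad\omega_1|l|\lesssim|k|+\frac m\theta,\qquad|k|\le\omega_1|\xi|.
\end{equation}
For $k\ne0$ this follows from $|k|/h\le\omega_1\le2|k|/h+1/\theta$ and $\theta|k|/h\le d\sk/(a\sh)\le d\sz/a$. For $k=0$ it follows from $\theta\omega_1=m/(\jap l+m/\theta)$ and $m\le N+|l|$.

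Define the symmetric coefficients
\[
c_{ij}=a\lambda\,\theta_i\theta_j\,\big(\omega_i|\xi_j|+\omega_j|\xi_i|\big)\,\jap\xi/|\xi|.
\]
If $h\ne0$, the last factor is at most $2$. If $h=0$, only $c_{12}=a\lambda\theta\omega_1\jap\xi$ and $c_{23}=a\lambda\jap\xi$ are nonzero. In both cases \eqref{mu} and \eqref{omega} give
\begin{equation}\label{cij}
\begin{gathered}
c_{11}\lesssim d^2\,\sr(1+Z),\qquad c_{12}\lesssim db\,\sm(1+Z),\qquad c_{13}\lesssim ad\,\sr,\\
c_{22}+c_{33}\lesssim a^2\,\sh,\qquad c_{23}\lesssim ab\,\sm.
\end{gathered}
\end{equation}
By \eqref{G}, $m=N\sm a$ and $\rho=N\sr\Lambda$,
\[
\Gamma^{-1/2}Wm\lesssim(\tau N)^{1/2}e^\Phi\Lambda^{19/2}aG^{-1/2}\jap\xi/|\xi|.
\]
We now write $f^i=\partial_j(u^jv^i)$ and use \eqref{comp} and the subadditivity of $\Phi$. With $\xi''=\xi-\xi'$,
\begin{equation}\label{conv}
\Gamma^{-1/2}[f](\xi)\lesssim(\tau N)^{1/2}\sum_{i,j}\frac{c_{ij}}{G^{1/2}}\int\Big(\frac{\Lambda(\xi)}{\Lambda(\xi')\Lambda(\xi'')}\Big)^{19/2}(p_j[u])(\xi')\,(p_i[v])(\xi'')\,d\xi'.
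\end{equation}
Pairs with $h(\xi')=h(\xi'')=0$ can be omitted from the integral, since $\xi\cdot\hat u(\xi')=0$ for them.

\subsection{The nine interactions}

Rename $\xi',\xi''$ as $\xi_L,\xi_H$ so that $\rho(\xi_L)\le\rho(\xi_H)$. A subscript $L$ or $H$ on a symbol shows where it is evaluated. Symbols without such a subscript are evaluated at $\xi=\xi_L+\xi_H$. Set
\begin{equation}\label{K}
\mathcal K=(1+Z+Z_L+Z_H)(1+Y_L+Y_H+\sy_L)+\sr_L^{-1/2}.
\end{equation}

\begin{lemma}\label{lem:nine}
If $h_L+h_H\ne0$, then for all $i,j$,
\[
G^{-1/2}c_{ij}\,p_i(\xi_L)\,p_j(\xi_H)\lesssim\Lambda_L^3\,\mathcal K\,(\tau\Gamma_L+\tau\Gamma_H)^{1/2}.
\]
\end{lemma}

\begin{proof}
The values of $a,b,d,\Lambda$ at $\xi$ and at $\xi_H$ differ by at most $\lambda\rho_L$, hence by a factor at most $\Lambda_L$. At the cost of $\Lambda_L^3$, we may therefore evaluate $G^{-1/2}$ and the factors $a,b,d$ in \eqref{cij} at $\xi_H$.

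Divide these factors $a,b,d$ by the denominator of $p_j(\xi_H)$, and discard the denominator of $p_i(\xi_L)$. The result is $d_H\le G_H$ if $i=1$, and at most $b_H\le G_H^{1/2}$ if $i=2,3$. So the left side is $\lesssim\Lambda_L^3G_H^{1/2}S_{ij}$ for $i=1$, and $\lesssim\Lambda_L^3S_{ij}$ for $i=2,3$, with $S_{ij}$ as follows.
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|l|l}
(i,j)&S_{ij}&\text{bound for }\sr_H^{-1/2}S_{ij}\\\hline
(1,1)&(1+Z)\,\sr\,\sy_L\sy_H&(1+Z)\,\sy_L\\
(1,2)&(1+Z)\,\sm\,\sy_L\sw_H&(1+Z)(\sw_H+\sy_L)\\
(1,3)&\sr\,\sy_L\sv_H&(1+Z_H)\,\sy_L\\\hline
(2,1)&(1+Z)\,\sm\,\sw_L\sy_H&(1+Z)\,\sw_L\\
(2,2)&\sh\,\sw_L\sw_H&\sw_L+\sw_H\\
(2,3)&\sm\,\sw_L\sv_H&(1+Z_H)\,\sw_L\\\hline
(3,1)&\sr\,\sv_L\sy_H&\sv_L\\
(3,2)&\sm\,\sv_L\sw_H&(1+Z_L)\,\sw_H+\sv_L\\
(3,3)&\sh\,\sv_L\sv_H&\sv_L+\sv_H
\end{array}
\]
The last column comes from \eqref{five} and $\sm_L\le\sr_L\le\sr_H$. Before applying them, we use $\sh\le\sm\le\sm_L+\sm_H$ in the rows with $j=2$, $\sh\le\sh_L+\sh_H$ in the row $(3,3)$, and $\sm\le\sr\le2\sr_H$ in the other rows.

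Let $E=(1+\tau\Gamma_L+\tau\Gamma_H)^{1/2}$. By \eqref{G}, \eqref{Orr} and \eqref{five},
\begin{gather*}
G_H^{1/2}\lesssim E,\qquad G_H^{1/2}\sw_H\lesssim(1+Y_H)E,\qquad\sw_L\lesssim(1+Y_L)E,\\
\sv_L+\sv_H\lesssim\sr_L^{-1/2}+Z_L+Z_H.
\end{gather*}
Hence each of the nine terms is $\lesssim\Lambda_L^3\,\mathcal K\,\sr_H^{1/2}E$. As $\sr_H\le1$, it remains to check that $\sr_H\lesssim\tau\Gamma_L+\tau\Gamma_H$. This follows from $\tau\Gamma_H\gtrsim\sr_HG_H$, unless $h_H=0$ and $t>1/\nu$. In that case $h_L\ne0$, so $\tau\Gamma_L\ge1$.
\end{proof}

Since $\Lambda\le2\Lambda_H$, \eqref{conv} and Lemma \ref{lem:nine} yield
\[
\Gamma^{-1/2}[f](\xi)\lesssim\tau N^{1/2}\int\Lambda_L^{-6}\,\mathcal K\,\big(\Gamma(\xi')^{1/2}+\Gamma(\xi'')^{1/2}\big)[u](\xi')\,[v](\xi'')\,d\xi'.
\]
Split the integral according to whether $\xi_L$ is $\xi'$ or $\xi''$. By Lemma \ref{lem:kernel} and duality, the kernel $\Lambda_L^{-6}\mathcal K$ maps $L^2\times L^2$ to $L^2$ with norm $\lesssim N^{3/2}$. This proves \eqref{goal}. Proposition \ref{prop:bil} follows, and the proof of Theorem \ref{thm1} is complete.

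\section{Weak solutions and the whole space}

\subsection{Proof of Theorem \ref{thm2}(i)}

For $\sigma\ge1/2$, use Theorem \ref{thm1} and weak-strong uniqueness. For $\sigma<1/2$ we split the data, in the manner of Calder\'on \cite{Cal}. Let $v_{in}$ be the part of $u_{in}$ with frequencies $|\xi|\le\nu^{-1/2}$. Then
\[
\norm{v_{in}}_{H^{1/2}}\lesssim\delta\nu,\qquad\norm{u_{in}-v_{in}}_{L^2}\lesssim\delta\nu^{5/4}.
\]
Let $v$ be the solution with data $v_{in}$ given by Theorem \ref{thm1}, and let $w=u-v$. On $[0,1]$ we have $\norm v_{L^3}\lesssim\norm v_{H^{1/2}}\lesssim\delta\nu$, so
\[
\Big|\int(w\cdot\nabla v)\cdot w\Big|\le\norm w_{L^6}\norm{\nabla w}_{L^2}\norm v_{L^3}\lesssim\delta\nu\norm w_{H^1}^2.
\]
For small $\delta$, \eqref{rel} and Gr\"onwall's lemma give
\[
\sup_{[0,1]}\norm w_{L^2}^2+\nu\int_0^1\norm w_{H^1}^2\lesssim\delta^2\nu^{5/2}.
\]
We can thus choose $s\in(0,\frac12)$, admissible in \eqref{EI}, with $\norm{w(s)}_{H^1}\lesssim\delta\nu^{3/4}$. By interpolation $\norm{w(s)}_{H^{1/2}}\lesssim\delta\nu$, and so $\norm{u(s)}_{H^{1/2}}\lesssim\delta\nu$. Theorem \ref{thm1} and weak-strong uniqueness, applied from time $s$, give the result.\qed

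\subsection{Proof of Corollary \ref{cor}}

The change of variables
\begin{equation}\label{wall}
u(t,\cdot)=\nu^{1/2}U(t,\nu^{-1/2}\,\cdot)
\end{equation}
turns \eqref{NSC} into the same equation with viscosity $1$. On $\R^3$ we may therefore assume that the viscosity is $1$.

Approximate the data in $H^{1/2}(\R^3)$ by divergence free fields $U_{in}^{(j)}\in C_c^\infty$, and periodize them in $x$ and $z$ with period $2\pi R_j$. Through \eqref{wall} they correspond to data $u_{in}^{(j)}$ on $\T\times\R\times\T$ with viscosity $\nu_j=R_j^{-2}$. If $R_j\to\infty$ fast enough, convergence of Riemann sums gives $\nu_j^{-1}\norm{u^{(j)}_{in}}_{H^{1/2}}\to\epsilon<\delta_0$, so Theorem \ref{thm1} applies.

Fix $T$. For large $j$ we have $n=\theta=1+t$ on $[0,T]$, and \eqref{Linf} becomes
\[
\norm{\nabla^iU^{(j)}(t)}_{L^\infty}\lesssim(1+t)^{1/2}t^{-(i+1)/2}(\epsilon+o(1)),\qquad i=0,1.
\]
On $[0,T]$ the sequence $U^{(j)}$ is bounded in $L^\infty L^2\cap L^2H^1$ by the energy equality, and in $L^4L^6$ by \eqref{Hhalf} and scaling. The equation bounds $\partial_tU^{(j)}$ in $L^{4/3}H^{-1}_{loc}$. By the Aubin-Lions lemma, a subsequence converges in $L^2_{loc}$ to a global solution on $\R^3$ with the same bounds. Uniqueness in the class $L^4L^6$ follows from the energy estimate for the difference of two solutions.\qed

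\section{Optimality}\label{sec:opt}

In this section we prove Theorem \ref{thm2}(ii). Constants may depend on $M$ and $\sigma$. With viscosity $1$ and $p=0$, \eqref{NSC} has the exact plane wave solutions
\[
U^*=Ae^{-q^2t}\cos(qz)\,(-t,1,0)=\nabla\times\Psi,\qquad\Psi=Aq^{-1}e^{-q^2t}\sin(qz)\,(1,t,0).
\]
If $A=6Mq$ and $t_*=q^{-2}$, then $\partial_zU^{*,1}(t_*)=(6M/e)\sin(qz)$. Fix $\chi\in C_c^\infty(\R)$ equal to $1$ on $[-1,1]$. We localize $U^*$ in two ways.
\begin{itemize}
\item[(a)] Take $q=1$ and $\chi_R=\chi(y/R)$ on $\T\times\R\times\T$. Put $\kappa=1$.
\item[(b)] Take $q=1/(6M)$ and $\chi_R=\chi((x-ty)/R)\chi(y/R)\chi(z/R)$. Work with periods $2\pi\nu^{-1/2}$ in $x,z$, where $\nu$ is so small that the support of $\chi_R$ stays in one cell for $t\le t_*$. Put $\kappa=3$.
\end{itemize}
Let $U_R=\nabla\times(\chi_R\Psi)=\chi_RU^*+\nabla\chi_R\times\Psi$. We have $(\partial_t+y\partial_x)\chi_R=0$ and $U^*\cdot\nabla U^*=0$. Hence, on $[0,t_*]$, $U_R$ solves the equation up to a force of size $O(R^{-1})$ supported in a set of measure $O(R^\kappa)$. Moreover $\nabla U_R=O(1)$. By \eqref{rel} and Gr\"onwall's lemma, every Leray solution $U$ with data $U_R(0)$ satisfies
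\[
\norm{U(t_*)-U_R(t_*)}_{L^2}=O(R^{\kappa/2-1}),
\]
uniformly in the periods.

Define $\psi_R$ like $\chi_R(t_*)$, with $\chi$ replaced by a nonzero, nonnegative bump function supported in $(-1,1)$. Then $\int\psi_R\approx R^\kappa$, and integrating by parts in the error term gives
\[
\int\partial_zU^1(t_*)\,\psi_R\sin(qz)=\frac{6M}e\int\psi_R\sin^2(qz)+O(R^{\kappa-1})=\Big(\frac{3M}e+O(R^{-1})\Big)\int\psi_R.
\]
Since $3>e$, we can fix $R=R(M)$ so that $\norm{\partial_zU^1(t_*)}_{L^\infty}\ge M$. In case (b) we also require $\norm{\nabla U_R(0)}_{L^\infty}\le q+O(R^{-1})\le1/(2M)$.

In case (a), $U$ is a smooth streak with $U^1(0)=0$. The solution \eqref{streakscale} then has data of size $O(\nu)$ in $H^\sigma\cap W^{1,\infty}$, and $\norm{\partial_zu^1(1/\nu)}_{L^\infty}\ge M$. It is the only Leray solution with these data. This settles $\sigma\ge1/2$.

In case (b), define $u$ by \eqref{wall}, which preserves Leray solutions and the $L^\infty$ norm of the gradient. Then $\norm{u_{in}}_{L^2}\lesssim\nu^{5/4}$ and $\norm{u_{in}}_{H^1}\lesssim\nu^{3/4}$, so $\norm{u_{in}}_{H^\sigma}\lesssim\nu^{5/4-\sigma/2}$ for $0\le\sigma\le1$. For small $\nu$ we have $\norm{u_{in}}_{W^{1,\infty}}\le1/M$, while $\norm{\partial_zu^1(t_*)}_{L^\infty}\ge M$ at $t_*=36M^2$. This settles $\sigma<1/2$.\qed

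\appendix
\section{A convolution estimate}

\begin{lemma}\label{lem:kernel}
For every $t>0$,
\begin{equation}\label{vol}
\norm{\Lambda^{-6}\sr^{-1/2}}_{L^2_\xi}^2\lesssim N^3/n.
\end{equation}
With $\mathcal K$ as in \eqref{K}, and for all $g_0,g_1,g_2\ge0$,
\[
\iint\Lambda_L^{-6}\,\mathcal K\,g_0(\xi_L+\xi_H)\,g_1(\xi_L)\,g_2(\xi_H)\,d\xi_L\,d\xi_H\lesssim N^{3/2}\norm{g_0}_{L^2}\norm{g_1}_{L^2}\norm{g_2}_{L^2}.
\]
\end{lemma}

\begin{proof}
We have $\Lambda^{-12}\le(1+\lambda\theta|k|)^{-4}(1+\lambda|(\eta,l)|)^{-8}$ and $1/\sr\le1+N/(1+|(\eta,l)|)$. Integration in $(\eta,l)$ gives $O(N^2)$, and summation in $k$ gives $O(1+N/\theta)$. This proves \eqref{vol}.

On $\R$, on $\mathbb Z$, or on a product of these, the Cauchy-Schwarz inequality gives
\begin{equation}\label{CS}
\iint\varphi\;g_0(s+s')\,g_1(s)\,g_2(s')\,ds\,ds'\le\norm\varphi_{L^2}\norm{g_0}_{L^2}\norm{g_1}_{L^2}\norm{g_2}_{L^2}
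\end{equation}
whenever $\varphi$ is a function of just one of $s$, $s'$ and $s+s'$. Together with \eqref{vol}, this handles the term $\sr_L^{-1/2}$ in $\mathcal K$. For the other terms we use
\[
\Lambda_L^{-6}\le(1+\lambda|\eta_L|)^{-2}(1+\lambda|l_L|)^{-2}(1+\lambda\theta|k_L|)^{-2}
\]
and apply \eqref{CS} term by term, successively in $\eta$, $l$ and $k$.

\emph{The variables $\eta$.} We claim that, uniformly in $l$,
\[
\int(1+\lambda|\eta|)^{-4}\sy^2\,d\eta\lesssim N\zeta(k),\qquad\zeta(k)=\begin{cases}\log\big(2+N/(\theta|k|)\big),&k\ne0,\\1+N/\theta,&k=0.\end{cases}
\]
For $k\ne0$ this follows from $\sy^2\le1+2N/(\theta|k|+|\eta|)$. For $k=0$ we have $\sy\lesssim1$ where $\jap\xi\ge N$. Where $\jap\xi\le N$, we have $m\approx\jap\xi$ and
\[
\sy^2\lesssim N\big(\jap l^2\jap\xi^{-3}+\theta^{-2}\jap\xi^{-1}\big),
\]
whose integral over that region is $\lesssim N(1+\theta^{-2}\log2N)\lesssim N\zeta(0)$. By the claim and \eqref{YZ}, the factor $(1+\lambda|\eta_L|)^{-2}(1+Y_L+Y_H+\sy_L)$ contributes $O\big((N\zeta(k_L))^{1/2}\big)$.

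\emph{The variables $l$.} By \eqref{YZ} and $n\ge1$, the factor $(1+\lambda|l_L|)^{-2}(1+Z+Z_L+Z_H)$ contributes $O\big((Nn)^{1/2}\big)$.

\emph{The variables $k$.} Comparing the sum over $k\ne0$ with an integral gives
\[
\sum_k(1+\lambda\theta|k|)^{-4}\zeta(k)\lesssim1+N/\theta\approx N/n.
\]
The total is $N^{1/2}(Nn)^{1/2}(N/n)^{1/2}=N^{3/2}$.
\end{proof}

\end{document}
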